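\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[theo]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\step}[1]{\medskip\noindent{\it #1}}

\begin{document}
\title{\bf Convexity of level sets for elliptic problems: counterexamples in every convex domain but the ball}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We consider positive solutions of $\Delta u+f(u)=0$ vanishing on the boundary of a bounded convex domain of $\R^N$, $N\ge2$. We prove that balls are the only domains in which the superlevel sets are convex for every $f$. In any other domain, convexity fails for a strictly stable energy minimizer. For an open dense set of domains one can take $f\ge1$, but in some planar domains other than discs $f$ cannot be positive. Finally, when $N\ge3$, a superlevel set of a strictly stable solution can have arbitrarily many components.
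\end{abstract}

\section{Introduction and main results}

This paper studies the shape of the solutions $u\in C^2(\Omega)\cap C(\overline\Omega)$ of
\begin{equation}\label{pb}
\Delta u+f(u)=0\ \text{ in }\Omega,\qquad u=0\ \text{ on }\partial\Omega,\qquad u>0\ \text{ in }\Omega,
\end{equation}
where $\Omega\subset\R^N$ is a bounded convex domain, not necessarily smooth, and $N\ge2$. A solution is \emph{quasiconcave} if all the sets $\{u>t\}$ are convex. It is \emph{strictly stable} if the principal Dirichlet eigenvalue of $-\Delta-f'(u)$ is positive. The energy of the problem is
$$I_f(u)=\int\Big(\frac{|\nabla u|^2}{2}-F(u)\Big),\qquad F(s)=\int_0^sf,\qquad u\in H^1_0(\Omega),$$
with the convention $f(s)=f(0)$ for $s<0$.

Lions \cite[Remark 3]{L} conjectured that solutions are quasiconcave for general $f$. This holds for $f=1$, for $f(u)=\lambda u$ and for sublinear powers \cite{ML,BL,Ke}; see \cite{Z2} for a survey. It also holds in balls. Indeed, by Gidas, Ni and Nirenberg \cite{GNN}, if $f$ is locally Lipschitz and the smooth convex domain $\Omega$ is symmetric about $\{x\cdot e=0\}$, then so is $u$, and $\partial_eu<0$ where $x\cdot e>0$.

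Hamel, Nadirashvili and Sire \cite[Theorem 1.1]{HNS} disproved the conjecture. They found elongated planar domains and smooth functions $f\ge1$ for which \eqref{pb} has both a quasiconcave solution and a non-quasiconcave one. Gui, Ruiz, Xie and Xu \cite{GRXX} gave a stable counterexample in an infinite strip. Recently Zhang \cite{Z} built uniformly convex planar domains in which the minimal solution, for $f(u)=e^u$ or $(1+u)^p$, is strictly stable and not quasiconcave. In these works the domain is two-dimensional, long, and chosen for the purpose. Our first result determines all the domains in which the conjecture holds.

\begin{theo}\label{th1}
Let $N\ge2$ and let $\Omega\subset\R^N$ be any bounded convex domain which is not a ball. Then there is a bounded $C^\infty$ function $f$ with $f(0)>0$ such that $I_f$ has a unique minimizer $u$, and $u$ is a strictly stable solution of \eqref{pb} which is not quasiconcave.

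Hence all solutions of \eqref{pb} are quasiconcave for all smooth $f$ if and only if $\Omega$ is a ball.
\end{theo}

The function $f$ may change sign here. For most domains one can keep the condition $f\ge1$ of \cite{HNS} and rule out quasiconcave solutions altogether.

\begin{theo}\label{th2}
Let $N\ge2$. Let $\mathcal S$ be the set of bounded convex domains of $\R^N$ for which there is a bounded $C^\infty$ function $f\ge1$ such that \eqref{pb} has solutions and none of them is quasiconcave. Then $\mathcal S$ is open and dense for the Hausdorff distance, and contains all ellipsoids other than balls. A domain $\Omega$ of inradius $R$ belongs to $\mathcal S$ as soon as
\begin{equation}\label{H}
\text{some ball of radius $r<R$ in $\Omega$ touches $\partial\Omega$ at two points more than $r$ apart.}
\end{equation}
\end{theo}

It is natural to ask whether Theorem \ref{th1} always holds with a positive $f$. It does not.

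\begin{theo}\label{th3}
Let $n\ge4000$ be even and let $\Omega\subset\R^2$ be a $C^\infty$ uniformly convex domain with the symmetries of a regular $n$-gon. Then, for every positive $C^\infty$ function $f$, every solution of \eqref{pb} is quasiconcave.
\end{theo}

We then turn to a much weaker property, the connectedness of the superlevel sets. Cabr\'e and Chanillo \cite{CC} proved that, for $f\ge0$, a semi-stable solution in a uniformly convex planar domain has exactly one critical point; see also \cite{DGM}. Solutions with many maxima exist in nearly convex domains \cite{GG,DG}, but we know of no earlier example in a convex one. The theorem of \cite{CC} turns out to fail in every higher dimension.

\begin{theo}\label{th4}
Let $N\ge3$ and $k\ge2$. There are a $C^\infty$ uniformly convex bounded domain $\Omega\subset\R^N$ and a bounded nondecreasing $C^\infty$ function $f\ge1$ such that $I_f$ has a unique minimizer $u$, this minimizer is strictly stable, and some superlevel set of $u$ has at least $k$ connected components. If $f$ is not required to be monotone, $\Omega$ can be taken arbitrarily $C^\infty$-close to a ball.
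\end{theo}

\begin{rem}
Our nonlinearities depend on the domain and are not convex, so these results do not contain those of \cite{Z} on the model nonlinearities. Theorems \ref{th2} and \ref{th3} do not classify all domains for positive $f$, and the number $4000$ is not meant to be sharp.
\end{rem}

Several ideas below have earlier sources. Concentrating $f$ near one level to destroy convexity goes back, for convex rings, to Acker \cite{A} and Monneau and Shahgholian \cite{MS}. A test on three aligned points is used in \cite{HNS}, and slowly varying domains in \cite{W,Z}. Proving convexity by deformation to a ball is classical \cite{CF,Ko}.

\section{Counterexamples in a given domain: proofs of Theorems \ref{th1} and \ref{th2}}\label{sec2}

The proof has six steps. After some preliminaries, we show that a counterexample in an inner parallel set of $\Omega$ produces one in $\Omega$. We then add a thin boundary layer, whose thickness depends on the \emph{square} of the slope of the solution above it. This layer destroys convexity near a corner, and also along a long flat side. Lastly, every domain but the ball has an inner parallel set of one of these two types.

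We call $g:[0,\infty)\to\R$ \emph{admissible} if it is bounded and Lipschitz and $g(0)\ge0$. Its primitive is denoted by $G$. Let $K\neq\R^N$ be a convex domain, possibly unbounded. A \emph{solution for $(K,g)$} is a bounded nonnegative function $v\in C^2(K)\cap C(\overline K)$ with $\Delta v+g(v)=0$ in $K$ and $v=0$ on $\partial K$. We extend it by $0$. It is a \emph{minimizer} if no perturbation in $C_c^\infty(K)$ lowers the energy on its support. When $K$ is bounded, minimizers exist and are the minimum points of $I_g$ in $H^1_0(K)$.

We use two elementary barriers. First, let $p\in\partial K$ and let $t(x)$ be the distance to a supporting hyperplane at $p$. If $0\le w\le M$ and $-\Delta w\le\Lambda$ in $K\cap B_\rho(p)$, with $\Lambda\ge0$, and if $w=0$ on $\partial K$, comparison in a half-ball gives
\begin{equation}\label{bdry}
w\le C_N\,(M/\rho+\Lambda\rho)\,t\quad\text{in }K\cap B_{\rho/2}(p).
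\end{equation}
Secondly, let $\Theta(s)$ be the mean of $e^{s\omega_1}$ over $\omega\in\mathbb S^{N-1}$, so that $\log\Theta(s)\sim s$ as $s\to\infty$. If $w\le M$ and $\Delta w\ge\kappa^2w$ in $B_\rho(p)$, with $M\ge0$, then
\begin{equation}\label{exp}
w(x)\le M\,\Theta(\kappa|x-p|)/\Theta(\kappa\rho).
\end{equation}

\step{Step 1: compactness and choice of a minimizer.} We write $K_n\to K$ if every compact subset of $K$ eventually lies in $K_n$ and every point outside $\overline K$ eventually lies outside $K_n$.

\begin{lem}\label{comp}
Let $K_n\to K$, let $g_n\to g$ uniformly, and let $v_n$ be uniformly bounded solutions (resp.\ minimizers) for $(K_n,g_n)$. Then a subsequence converges locally uniformly in $\R^N$ to a solution (resp.\ minimizer) for $(K,g)$.
\end{lem}

\begin{proof}
By \eqref{bdry} and interior estimates, the $v_n$ are uniformly Lipschitz in $\R^N$ and precompact in $C^1_{loc}(K)$. The equation, the boundary condition and minimality pass to the limit.
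\end{proof}

The uniform bound is automatic if the $K_n$ lie in slabs of fixed width. It also holds, with $v_n\le2$, if each $K_n$ is bounded and $g_n=0$ on $[2,\infty)$.

Let $\mathcal M$ be the set of bounded convex domains $K$ such that, for some admissible $g$, no minimizer for $(K,g)$ is quasiconcave. Quasiconcavity passes to limits. So by Lemma \ref{comp} this property of $(K,g)$ survives small perturbations of $K$ and of $g$.

The same is true of the property that no \emph{solution} is quasiconcave. If it holds with an admissible $g\ge0$, then $K\in\mathcal S$: smooth $g$, add a small constant $\eta>0$, and divide the solutions by $\eta$. Thus $\mathcal S\subset\mathcal M$, and both sets are open and invariant under similarities.

\begin{lem}\label{select}
Let $K$ be bounded and let $g$ be admissible and smooth. For almost every $\eta>0$ there is a unique minimizer for $(K,g+\eta)$. It is positive and strictly stable.
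\end{lem}

\begin{proof}
The function $m(\eta)=\min I_{g+\eta}$ is concave, so it has a second order Taylor expansion at almost every $\eta$. Fix such an $\eta$. Every minimizer $u$ is positive by the strong maximum principle and satisfies $\int u=-m'(\eta)$. The maximum and the minimum of two minimizers are minimizers, so $u$ is unique.

The principal eigenvalue of $-\Delta-g'(u)$ is nonnegative. Suppose it is zero, with eigenfunction $\varphi>0$. For any $A>0$, testing with $u+Ah\varphi$ gives
$$m(\eta+h)\le m(\eta)+hm'(\eta)-Ah^2\int\varphi+o(h^2)\quad\text{as }h\to0^+.$$
This is impossible for large $A$.
\end{proof}

\step{Step 2: passing to inner parallel sets.} Let $d=\dist(\cdot,\partial\Omega)$. For $0<r<R$, where $R$ is the inradius, the set $\Omega_r=\{x\in\Omega;\ d(x)>r\}$ is a convex domain.

\begin{lem}\label{transfer}
Let $g$ be admissible. For $\kappa>0$ put $T=e^{\kappa r}$ and
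$$f_\kappa(s)=g((s-T)_+)+\kappa^2(T-s)_+.$$
Let $u_\kappa$ be solutions (resp.\ minimizers) for $(\Omega,f_\kappa)$, with $\kappa\to\infty$. Along a subsequence, $(u_\kappa-T)_+$ converges uniformly to a solution (resp.\ minimizer) for $(\Omega_r,g)$.

Consequently, if $\Omega_r$ belongs to $\mathcal M$ or to $\mathcal S$, then so does $\Omega$.
\end{lem}

\begin{proof}
Put $v_\kappa=u_\kappa-T$ and $z_\kappa=(v_\kappa)_-$, where $s_-=\max(-s,0)$. Then $z_\kappa\le T$ and $\Delta z_\kappa\ge\kappa^2z_\kappa$ weakly. By \eqref{exp}, $z_\kappa(x)\le e^{\kappa r}/\Theta(\kappa d(x))$. Hence $\kappa^2z_\kappa\to0$ locally uniformly in $\Omega_r$.

Let $\Lambda>\|g\|_\infty$ and $\ell=\operatorname{diam}\Omega$, and let $\psi$ solve
$$-\psi''=\Lambda+\kappa^2\psi_-,\qquad\psi(r)=0,\qquad\psi'(r)=\Lambda\ell.$$
This function is nondecreasing on $[0,\ell]$ and satisfies $\psi(t)\le\Lambda\ell(t-r)_+$. For large $\kappa$,
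$$-\psi(0)=\Lambda\ell\kappa^{-1}\sinh\kappa r+\Lambda\kappa^{-2}(\cosh\kappa r-1)\le T.$$
Now $-\Delta v_\kappa\le\Lambda+\kappa^2(v_\kappa)_-$, and $s\mapsto s_-$ is nonincreasing. The comparison principle gives $v_\kappa\le\psi(t(x))$ for the distance $t(x)$ to any supporting hyperplane of $\Omega$. Thus $v_\kappa\le\Lambda\ell(d-r)_+$.

It follows that a subsequence of $v_\kappa$ converges in $C^1_{loc}(\Omega_r)$ to a solution $v$ for $(\Omega_r,g)$, and that $(v_\kappa)_+\to v$ uniformly.

Suppose the $u_\kappa$ are minimizers, and let $\varphi\in C_c^\infty(\Omega_r)$. The competitor $\max(v_\kappa+\varphi,-z_\kappa)$ equals $v_\kappa$ off the support of $\varphi$ and tends to $(v+\varphi)_+$ in $H^1_{loc}(\Omega_r)$. Its negative part is at most $z_\kappa$, so the $\kappa^2$ term in its energy tends to $0$ on that support. There we obtain $I_g(v)\le I_g((v+\varphi)_+)\le I_g(v+\varphi)$.

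For the last assertion, note that $(u_\kappa-T)_+$ is quasiconcave if $u_\kappa$ is, and that $f_\kappa\ge0$ if $g\ge0$.
\end{proof}

\step{Step 3: a boundary layer.} For admissible $g$ and $0<\delta<1$, $q\ge0$, set
$$g_\delta(s)=g(s)+\delta^{-2}(\delta-s)_+,\qquad H(q)=\int_{1/2}^1\frac{ds}{\sqrt{q^2+s^2}}.$$
The function $H$ is decreasing and $H(0)-H(q)\le q^2$.

\begin{lem}\label{layer}
Let $K\subset\{x_N>0\}$ be a convex domain containing two balls which touch $\{x_N=0\}$ at $p_1$ and $p_3$. Call the second ball $B$, and let $p_2=(1-\tau)p_1+\tau p_3$ with $0<\tau<1$. For a sequence $\delta\to0$, let $u_\delta\le2$ be quasiconcave solutions for $(K,g_\delta)$. Assume that
$$u_\delta\le q_2x_N+C\delta\ \text{ in $K$ near }p_2,\qquad u_\delta\ge q_3\dist(\cdot,\partial B)\ \text{ in $B$ near }p_3,$$
where $q_2,q_3,C\ge0$ and the neighborhoods do not depend on $\delta$. Then
\begin{equation}\label{key}
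q_2^2\ge\tau\,\big(H(0)-H(q_3)\big).
\end{equation}
\end{lem}

\begin{proof}
Since $-\Delta(u_\delta-\delta)_+\le\|g\|_\infty$, estimate \eqref{bdry} gives $u_\delta\le\delta+C'x_N$ near each $p_i$. Along a subsequence, the functions $u_\delta(p_i+\delta X)/\delta$ therefore converge to nonnegative solutions $W_i$ of
$$\Delta W+(1-W)_+=0\ \text{ in }\{X_N>0\},\qquad W=0\ \text{ on }\{X_N=0\}.$$
They satisfy $W_2\le q_2X_N+C$ and $W_3\ge q_3X_N$.

Let $U_q(X_N)$ be the increasing one-dimensional solution given by $(U_q')^2=q^2+(1-U_q)_+^2$ and $U_q(0)=0$. Then $qX_N\le U_q\le qX_N+1$ and $U_q(H(q))=1/2$. The functions $(U_0-W_1)_+$, $(W_2-U_{q_2})_+$ and $(U_{q_3}-W_3)_+$ are bounded, subharmonic and zero on the boundary. By the Phragm\'en--Lindel\"of principle they vanish.

Fix $\eta>0$. For small $\delta$, the points $p_1+\delta(H(0)+\eta)e_N$ and $p_3+\delta(H(q_3)+\eta)e_N$ lie in the convex set $\{u_\delta>\delta/2\}$. So does their convex combination above $p_2$. Since $W_2\le U_{q_2}$, we get $H(q_2)\le(1-\tau)H(0)+\tau H(q_3)+\eta$. Letting $\eta\to0$ gives \eqref{key}.
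\end{proof}

In the next two steps we contradict \eqref{key} by making $q_2^2/\tau$ small while $q_3>0$ stays fixed. We write $w=(u_\delta-\delta)_+$ throughout.

\step{Step 4: domains with a corner.}

\begin{lem}\label{corner}
Let $K$ be a bounded convex domain with two distinct outer unit normals at some boundary point. Then $K\in\mathcal M$. If their angle exceeds $\pi/3$, then $K\in\mathcal S$.
\end{lem}

\begin{proof}
Place the point at the origin. As $n\to\infty$, $nK$ tends to an open convex cone $\mathcal C$, contained in a wedge of opening $\omega<\pi$. In the second case $\omega<2\pi/3$. We shall find $g\le1$, vanishing on $[2,\infty)$, such that for small $\delta$ no minimizer $u_\delta\le2$ for $(\mathcal C,g_\delta)$ is quasiconcave. In the second case we shall have $g\ge0$ and the same conclusion for solutions. By Lemma \ref{comp}, $nK$ is then in $\mathcal M$, resp.\ $\mathcal S$, for large $n$, and hence so is $K$.

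Take a ball $B\subset\mathcal C$ touching $\partial\mathcal C$ at a point $p$. The normal at $p$ is unique, so $p\neq0$, and we may assume $|p|=1$. The tangent hyperplane at $p$ passes through $0$; call it $\{x_N=0\}$, with $\mathcal C\subset\{x_N>0\}$. The ball $sB\subset\mathcal C$ touches it at $sp$. For small $r>0$ choose
$$p_1=rp/2,\qquad p_2=rp,\qquad p_3=p,\qquad\text{so that }\tau\ge r/2.$$

Fix $1<\gamma<\gamma_1<\min(2,\pi/\omega)$, with $\gamma>3/2$ in the second case. Let $(\rho,\vartheta)$, $|\vartheta|<\omega/2$, be polar coordinates in the cross-section of the wedge. The function $\psi=\rho^\gamma\cos(\gamma_1\vartheta)$ satisfies $-\Delta\psi\ge c>0$ for $\rho<1$ and $\psi\ge c$ for $\rho=1$. We have $-\Delta w\le1$ and $w\le2$, and the region $\{\rho<1\}$ lies in a slab. The maximum principle gives
\begin{equation}\label{wedge}
w\le C_0|x|^\gamma\quad\text{for }|x|\le1,
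\end{equation}
with $C_0$ independent of $g$ and $\delta$.

\emph{Second case.} Take $g=g^0:=\min(1,(2-s)_+)$. Since $-\Delta u_\delta\ge1$ where $u_\delta<1$, the function $u_\delta$ lies above a fixed positive multiple of the torsion function of $B$. This gives $q_3>0$ independent of $r$. By \eqref{wedge} and \eqref{bdry} in $B_r(p_2)$, we may take $q_2=Cr^{\gamma-1}$. Then $q_2^2=o(r)$, and \eqref{key} fails for small $r$.

\emph{General case.} We add absorption at low levels. Put
$$\eps=2C_0(2r)^\gamma,\qquad\kappa=r^{-(1+\gamma)/2}.$$
As $r\to0$, $\kappa\eps\to0$, while $\kappa r=r^{-(\gamma-1)/2}\to\infty$. Let $g(s)=-\kappa^2s$ on $[0,\eps]$, let $g=g^0$ on $[2\eps,\infty)$, and let $g$ be affine in between.

For $\delta<\eps/2$, \eqref{wedge} gives $u_\delta\le\eps$ in $B_r(p_2)$, so $\Delta w\ge\kappa^2w$ there. By \eqref{exp}, $w\le\eps e^{-\kappa r/4}$ in $B_{r/2}(p_2)$ when $r$ is small. By \eqref{bdry} we may take $q_2=C\eps r^{-1}e^{-\kappa r/4}=o(r)$.

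It remains to find $q_3$. Let $v'$ be a minimizer for $(B,g)$ and put $v=\min(u_\delta,v')$. Since $u_\delta$ is a minimizer and $g_\delta\ge g$, the energies on $B$ satisfy
$$I_g(v)-I_g(v')=I_g(u_\delta)-I_g(\max(u_\delta,v'))\le I_{g_\delta}(u_\delta)-I_{g_\delta}(\max(u_\delta,v'))\le0.$$
So $v$ is also a minimizer for $(B,g)$. The primitives of $g$ and $g^0$ differ by at most $2\eps+2\kappa^2\eps^2=o(1)$. Hence $I_g(v)\le-c<0$, with $c$ independent of small $r$. In particular $v$ is positive, and it is radial by \cite{GNN}. If $\rho_B$ is the radius of $B$, the Pohozaev identity gives
$$\frac{\rho_B}2\int_{\partial B}|\nabla v|^2=N\int_BG(v)-\frac{N-2}2\int_B|\nabla v|^2\ge-NI_g(v)\ge Nc.$$
Thus $|\nabla v|\ge2q_3$ on $\partial B$, with $q_3>0$ independent of $r$ and $\delta$. For fixed $r$, $v$ is bounded in $C^2(\overline B)$ independently of $\delta$. Since $u_\delta\ge v$, the lower bound of Lemma \ref{layer} holds, and again \eqref{key} fails for small $r$.
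\end{proof}

\step{Step 5: domains with a long flat side.}

\begin{lem}\label{flat}
Let $L$ be a compact convex set of dimension $m$, with $1\le m\le N-1$. Then $K=nL+B_1(0)$ belongs to $\mathcal S$ for all large real $n$.
\end{lem}

\begin{proof}
Write $x=(y,z)\in\R^m\times\R^{N-m}$. We may assume that $L\subset\{z=0,\ y_1\ge0\}$ and that $L$ contains the closed $m$-dimensional ball of center $\rho e_1$ and radius $\rho$, for some $\rho>0$.

Let $\varphi(z)$ be the principal Dirichlet eigenfunction of $\{|z|<1\}$, with eigenvalue $\mu$. Let $\Phi(y)$ be that of $\{|y|<R_0\}$, where $R_0$ is chosen so that the eigenvalue is $1$. Both are normalized to have maximum $1$. Set
$$\eps=R_0/(n\rho),\qquad\lambda=\mu+\eps^2,\qquad g(s)=\lambda\min(s,(2-s)_+).$$
We apply Lemma \ref{layer} to the hyperplane $\{x_N=-1\}$, with
$$p_1=-e_N,\qquad p_2=e_1-e_N,\qquad p_3=n\rho e_1-e_N,\qquad\tau=\eps/R_0.$$
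The domain $K$ contains unit balls tangent at $p_1$ and $p_3$. Let $u_\delta$ be any solution for $(K,g_\delta)$. Then $0<u_\delta\le2$ in $K$.

The function $\underline v=\Phi(\eps y-R_0e_1)\varphi(z)\le1$ is the principal eigenfunction, with eigenvalue $\lambda$, of a product of balls $Z\subset K$. Since $g_\delta(s)\ge\lambda s$ on $[0,1]$, the function $\zeta=(\underline v-u_\delta)_+\in H^1_0(Z)$ satisfies $\int|\nabla\zeta|^2\le\lambda\int\zeta^2$. So it is a multiple of $\underline v$. As $u_\delta>0$ at the point $0\in\partial Z$, this multiple is zero. Hence $u_\delta\ge\underline v$, which gives $q_3>0$ independent of $\eps$.

By \eqref{bdry}, $w\le C_1\varphi(z)$ in $K$, with $C_1$ independent of small $\eps$ and $\delta$. The set $K'=K\cap\{y_1+1<\pi/(2\eps)\}$ lies in $\{y_1>-1,\ |z|<1\}$. Its principal eigenvalue is therefore at least $\mu+4\eps^2>\lambda$. Since $-\Delta w-\lambda w\le\lambda\delta$, the maximum principle yields
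$$w\le C_1\sin(\eps(y_1+1))\,\varphi(z)+C_\eps\delta\quad\text{in }K'.$$
So we may take $q_2=C\eps$. Then $q_2^2=o(\tau)$, and \eqref{key} fails for small $\eps$.
\end{proof}

\step{Step 6: conclusion.} Let $h$ be the support function of $\Omega$, so that $d(x)=\min_{|\nu|=1}(h(\nu)-x\cdot\nu)$. Call the minimizing $\nu$ the \emph{contact directions} at $x$. They point from $x$ to its nearest points on $\partial\Omega$. At $x\in\partial\Omega_r$ they generate the cone of outer normals of $\Omega_r$, by the subdifferential formula for the concave function $d$.

\begin{proof}[Proof of Theorem \ref{th1}]
If some $\Omega_r$ has two normals at a boundary point, then $\Omega\in\mathcal M$ by Lemmas \ref{corner} and \ref{transfer}.

Otherwise every outer unit normal of every $\Omega_r$ is a contact direction, so $\Omega_r$ has support function $h-r$. Letting $r\to R$ gives $\Omega=L+B_R(0)$, where $L=\{d=R\}$ is compact and convex with empty interior. Since $\Omega$ is not a ball, $L$ is not a point. Now $\Omega_r=L+B_{R-r}(0)$, so Lemmas \ref{flat} and \ref{transfer} give $\Omega\in\mathcal S\subset\mathcal M$.

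In both cases Step 1 allows us to smooth the nonlinearity and to add to it a small constant chosen by Lemma \ref{select}. The last assertion follows from \cite{GNN}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th2}]
Openness was shown in Step 1. Under \eqref{H}, the center of the ball is a point of $\partial\Omega_r$ with two normals at an angle larger than $\pi/3$. So $\Omega\in\mathcal S$ by Lemmas \ref{corner} and \ref{transfer}.

Now let $\Omega$ be strictly convex. Its largest inscribed ball is unique. Place its center at $0$ and let $S$ be the set of contact directions at $0$. We claim that \eqref{H} holds if
\begin{equation}\label{cap}
\text{there is a unit vector $e$ with }\ e\cdot\nu\le1/\sqrt2\ \text{ for all }\nu\in S.
\end{equation}
Take $x_r\in\partial\Omega_r$ with outer normal $e$. Write $e=\sum_{i=1}^N\mu_i\nu_i$, with $\mu_i\ge0$ and contact directions $\nu_i$ at $x_r$. If \eqref{H} fails, then $\nu_i\cdot\nu_j\ge1/2$ for all $i,j$. Hence
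$$\frac{N+1}{2N}\Big(\sum\mu_i\Big)^2\le|e|^2=1\le\Big(\sum\mu_i\Big)\max_ie\cdot\nu_i,$$
and so $\max_ie\cdot\nu_i\ge\sqrt{(N+1)/(2N)}$. As $r\to R$ we have $x_r\to0$, and this contradicts \eqref{cap}.

An ellipsoid other than a ball satisfies \eqref{cap}, with $e$ along a longest axis. Condition \eqref{cap} also holds if $S$ has at most $N+1$ points. Indeed, take a great circle orthogonal to all but three of them. Each of the remaining points excludes at most a quarter of this circle.

For density we may start from a smooth uniformly convex $\Omega$. Since $0$ lies in the convex hull of $S$, it lies in the convex hull of a set $S_0\subset S$ of at most $N+1$ points. Add to $h$ a small smooth nonnegative function vanishing exactly on $S_0$. The new domain is strictly convex and has the same largest inscribed ball, with contact set $S_0$. It therefore belongs to $\mathcal S$.
\end{proof}

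\section{Positive nonlinearities in symmetric domains: proof of Theorem \ref{th3}}

We deform $\Omega$ into a disc and show that a lower bound on the curvature of the level curves persists along the deformation. We place the center at $0$ and assume that the coordinate axes and the line $\arg x=\pi/n$ are symmetry axes. By \cite{GNN}, every solution has all the symmetries of the domain, and $0$ is its only critical point.

\step{Step 1: deformation to a disc.} Let $u_0$ be a solution, $M=u_0(0)$, and $\Omega^t=(1-t)\Omega+tB_1(0)$. Extend $f$ to a smooth positive function on $\R$. Following an idea of Holzmann and Kielh\"ofer \cite{HK}, we fix the amplitude and solve for $u$ and $\lambda>0$ in
\begin{equation}\label{def}
\Delta u+\lambda f(u)=0\ \text{ in }\Omega^t,\qquad u=0\ \text{ on }\partial\Omega^t,\qquad u(0)=M.
\end{equation}
On symmetric functions, the linearization in $(u,\lambda)$ is Fredholm of index zero. We show that it is injective by a nodal argument, as in \cite{DGP}.

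Let $(\varphi,\mu)$ be in the kernel, with $\mu\ge0$, and put $w=\varphi-\frac\mu{2\lambda}x\cdot\nabla u$. Then $\Delta w+\lambda f'(u)w=0$, $w(0)=0$, and $w\ge0$ on $\partial\Omega^t$. Suppose $w\not\equiv0$. By the local structure of nodal sets \cite{HW}, there are components $N^\pm$ of $\{\pm w>0\}$ with $0\in\partial N^\pm$.

In each half-domain $\{\pm x_i>0\}$, the function $\mp\partial_iu$ is a positive solution of the same equation and is not identically zero on the boundary. So the maximum principle holds there. A component on whose boundary $w$ vanishes must therefore meet both axes. By symmetry it then contains a Jordan curve around $0$. This applies to $N^-$. It then applies to $N^+$, which is enclosed by the first curve. The second curve separates $N^-$ from $0$, a contradiction. Hence $w\equiv0$, which forces $\mu=0$ and $\varphi=0$.

Solutions of \eqref{def} satisfy $0<u\le M$. Comparison with the torsion function bounds $\lambda$ above and away from zero. By Schauder estimates and the implicit function theorem, $(u_0,1)$ extends to a branch $(u_t,\lambda_t)$, $0\le t\le1$, which is continuous in $C^4$. From now on we fix $t$ and write $u,f$ for $u_t,\lambda_tf$.

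\step{Step 2: an auxiliary function.} Away from $0$, write $\nabla u=-q(\cos\theta,\sin\theta)$ with $q>0$. Define
$$D=q^{-2}\nabla u\cdot\nabla,\qquad T=q^{-1}(-\sin\theta,\cos\theta)\cdot\nabla,$$
$$a=T\theta,\qquad b=T\log q,\qquad\phi=f(u)/q^2>0.$$
The curvature of the level curves is $qa$. (The pair $(a,b)$ was studied for harmonic functions by Talenti \cite{T}.) We have $Du=1$ and $Tu=0$. The symmetry of $D^2u$ and the equation give
$$D\theta=-b,\qquad D\log q=a-\phi,\qquad[D,T]=\phi T,\qquad T\phi=-2\phi b.$$
Put $\alpha=Ta$ and $\beta=Tb$. Applying the commutator to $\theta,\log q,a,b$, we find
\begin{equation}\label{sys}
\begin{aligned}
Da&=\phi a-\beta,&\qquad D\alpha&=-T\beta+2\phi\alpha-2\phi ab,\\
Db&=\alpha+3\phi b,&D\beta&=T\alpha+4\phi\beta-6\phi b^2.
\end{aligned}
\end{equation}

For $0\le s\le u(x)$ let $\rho=q^2/(q^2+2F(u)-2F(s))$. Since $f>0$, we have $0<\rho\le1$. Set
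$$J=\int_0^u\rho^{5/2}ds,\qquad J_1=5\int_0^u\rho^{5/2}(1-\rho)\,ds,\qquad J_2=\int_0^u\rho^{5/2}(25-35\rho)(1-\rho)\,ds.$$
In the interior of the domain, $m:=J_1/J\in[0,5]$ and $J_2\ge-J$. From $D\log\rho=2(1-\rho)a-2\phi$ and $T\log\rho=2(1-\rho)b$ we obtain
\begin{equation}\label{J}
\begin{aligned}
DJ&=1+J_1a-5\phi J,&\qquad TJ&=J_1b,\\
DJ_1&=J_2a-\phi(7J_1-10J),&TJ_1&=J_2b.
\end{aligned}
\end{equation}

In the sector $0\le\arg x\le\pi/n$, the monotonicity from \cite{GNN} gives $0\le\theta\le\pi/n<10^{-3}$. By symmetry, $b=0$ on the two sides of the sector. In this sector let
$$\psi(\theta)=\tfrac32+500\,\theta^2\ \text{ where }b\le0,\qquad\psi(\theta)=\tfrac32+500\,(\pi/n-\theta)^2\ \text{ where }b>0.$$
Then
\begin{equation}\label{psi}
\tfrac32\le\psi\le2,\qquad|\psi'|\le1,\qquad\psi''=1000,\qquad\psi'b\le0.
\end{equation}
Finally set
$$\omega=3\psi J,\qquad X=a-\omega b^2,$$
and extend $X$ by symmetry. It is continuous on $\overline{\Omega^t}\setminus\{0\}$.

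\step{Step 3: a strong maximum principle.}

\begin{lem}\label{touch}
If $X\ge0$ in $\overline{\Omega^t}\setminus\{0\}$, then $X>0$ there.
\end{lem}

\begin{proof}
On $\partial\Omega^t$ we have $X=a>0$. In the interior, \eqref{sys} gives $(D^2+T^2)a=6\phi b^2+O(|a|+|\nabla a|)$ locally, and $X\ge0$ gives $b^2\le a/\omega$. The strong maximum principle yields $a>0$.

Suppose that $X$ vanishes at some point of the sector. Then $b\ne0$ there, so the point lies in the open sector and $X$ is smooth near it. Put $\vartheta=\psi'/\psi$. By \eqref{J},
$$D\omega=\omega_1-5\phi\omega,\quad T\omega=\omega_2,\qquad\text{where}\quad\omega_1=3\psi+\omega(ma-\vartheta b),\quad\omega_2=\omega(mb+\vartheta a).$$
Therefore
$$DX=\phi X-\beta-2\omega b\alpha-\omega_1b^2,\qquad TX=\alpha-2\omega b\beta-\omega_2b^2.$$
At our point $X=DX=TX=0$. With $\sigma=\omega b=a/b$, this gives
\begin{equation}\label{ab}
\begin{gathered}
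\omega_1=3\psi+m\sigma^2-\vartheta\sigma,\qquad\omega_2=m\sigma+\vartheta\sigma^2,\\
\alpha=b^2\,\frac{\omega_2-2\sigma\omega_1}{1+4\sigma^2},\qquad\beta=-b^2\,\frac{\omega_1+2\sigma\omega_2}{1+4\sigma^2}.
\end{gathered}
\end{equation}
We differentiate once more, using \eqref{sys} and $\beta=-2\omega b\alpha-\omega_1b^2$ at the point:
\begin{align*}
(D^2+T^2)X={}&-2\omega(\alpha^2+\beta^2)-4b(\omega_1\alpha+\omega_2\beta)-b^2(D\omega_1+T\omega_2)\\
&+\phi\,(6b^2+4\omega ab^2+8\omega b\alpha-2\omega_1b^2).
\end{align*}
Since $\omega_1=3(\psi+\psi J_1a-\psi'Jb)$ and $\omega_2=3(\psi J_1b+\psi'Ja)$, formulas \eqref{sys} and \eqref{J} give
$$D\omega_1+T\omega_2=-6\psi'b+\omega\Big(\frac{J_2}J+\frac{\psi''}\psi\Big)(a^2+b^2)+\phi\omega\big((10-6m)a+2\vartheta b\big).$$
Substituting \eqref{ab}, we get $(D^2+T^2)X=\omega b^4\mathcal A+\phi b^2\mathcal B$, where
\begin{align*}
\mathcal A&=\frac{6(\omega_1^2+\omega_2^2)}{1+4\sigma^2}+\frac{6\psi'}\sigma-\Big(\frac{J_2}J+\frac{\psi''}\psi\Big)(1+\sigma^2),\\
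(1+4\sigma^2)\,\mathcal B&=6(1-\psi)+(18+12m-72\psi)\sigma^2+24\vartheta\sigma^3-24\sigma^4.
\end{align*}
By \eqref{psi}, $\psi'\sigma\le0$ and $\psi\ge3/2$. As $m\le5$, it follows that $\mathcal B<0$. Moreover
$$\omega_1^2+\omega_2^2\le18\psi^2+2(m^2+\vartheta^2)\sigma^2(1+\sigma^2)\le72(1+\sigma^2)^2,$$
so $\mathcal A\le(432+1-500)(1+\sigma^2)<0$. Thus $(D^2+T^2)X<0$ at an interior minimum of $X$, which is impossible.
\end{proof}

\step{Step 4: conclusion.} By symmetry, $D^2u=-\frac12f(M)\,\mathrm{Id}+O(|x|^2)$, uniformly in $t$. Hence $a\ge c|x|^{-2}$ and $b=O(1)$ near $0$, while $\omega\le6M$. So $X>0$ in a punctured neighborhood of $0$ independent of $t$.

The set of $t$ for which $X>0$ on $\overline{\Omega^t}\setminus\{0\}$ is therefore open, and it is closed by Lemma \ref{touch}. It contains $t=1$, because $u_1$ is radial. Hence it contains $t=0$. The level curves of $u_0$ are thus Jordan curves of positive curvature, and Theorem \ref{th3} follows.\qed

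\section{Disconnected superlevel sets: proof of Theorem \ref{th4}}

We use a long domain whose cross-sections are boxes of varying shape. We construct $k$ nonlinearities, each of which has a nonzero minimizer on its own cross-section, but not on the cross-sections separating them. We then superpose these nonlinearities at very different amplitudes. For $a,b>0$, a bounded domain $\omega$ and $g\ge0$, let
$$\omega(a,b)=(-b,b)^{N-2}\times(-a,a),\qquad\Lambda_g(\omega)=\inf\Big\{\frac{\int|\nabla v|^2}{2\int G(v)}\,;\ v\in H^1_0(\omega),\ \int G(v)>0\Big\}.$$
If $\Lambda_g(\omega)<1$, the minimal energy in $\omega$ is negative. If $\Lambda_g(\omega)>1$, the only minimizer is $0$.

\step{Step 1: the cost of the lateral boundary.}

\begin{lem}\label{cost}
For every $\xi_0>0$ there are a smooth bounded nondecreasing function $g$, vanishing near $0$, and a constant $c>0$ such that
$$1+c/b\le\Lambda_g(\omega(1,b))\le1+\xi_0^2/b\quad\text{for all large }b.$$
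\end{lem}

\begin{proof}
Fix a smooth bounded concave nondecreasing $g_*$ with $g_*(s)=s$ on $[0,1]$. Fix also a smooth nondecreasing $\chi$ with $\chi=0$ on $[0,1]$ and $\chi=1$ on $[2,\infty)$. For small $\eta>0$ let $g(s)=A\chi(s/\eta)g_*(s)$, with $A$ chosen so that $\Lambda_g((-1,1))=1$. Then $A\to\pi^2/4$ as $\eta\to0$. The one-dimensional energy $e(w)=\int_{-1}^1(w'^2/2-G(w))$ is nonnegative on $H^1_0(-1,1)$.

\emph{Upper bound.} Here constants do not depend on $\eta$. Since $G(s)/s^2$ is nondecreasing on $(0,1]$, the infimum defining $\Lambda_g((-1,1))$ may be restricted to $w\ge0$ with $\max w\ge1$. Since $G(s)\le Cs$, it is attained by some $w$ with $\|w\|_{H^1}\le C$. This function satisfies $e(w)=0$ and $\int G(w)=\frac12\int w'^2\ge1$.

The concavity of $g_*$ gives $G(ts)\ge t^2G(s)-C\eta^2$ for $t\in[0,1]$, so $e(tw)\le C\eta^2$. Take
$$v(y,z)=\min\big(1,\eta(b-|y|_\infty)\big)\,w(z).$$
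The cut-off differs from $1$ on a set of measure at most $Cb^{N-3}/\eta$. Hence $I_g(v)\le C\eta b^{N-3}$, while $\int G(v)\ge b^{N-2}$ for large $b$. So $\Lambda_g(\omega(1,b))\le1+C\eta/b$, and we fix $\eta$ with $C\eta\le\xi_0^2$.

\emph{Lower bound.} Constants may now depend on $\eta$. For $w\in H^1_0(-1,1)$ put $m=\|w\|_{L^2}$. The bounds $G(s)\le Cs^2$ and $G(s)\le C|s|$ give
$$\int G(w)\le Cm^2,\qquad\int G(w)\le C(1+e(w)).$$
If $\|w\|_\infty\le\eta$, then $e(w)\ge m^2$ by Poincar\'e's inequality. Otherwise $e(w)\ge\eta^2-Cm^2$. Thus there is $m_0>0$ such that $e(w)\ge m^2$ whenever $m\le m_0$.

Let $v\in C_c^\infty(\omega(1,b))$ with $b\ge1$, and freeze all variables but $y_1$ and $z$. Put $m(y_1)=\|v(y,\cdot)\|_{L^2}$ and
$$\mathcal E=\int_{-b}^b\Big(\frac{m'^2}2+e(v(y,\cdot))\Big)dy_1.$$
If $m\le m_0$ throughout, then $\iint G(v)\le C\mathcal E$. Otherwise $m$ rises from $0$ to $m_0$ on some interval. There the integrand is at least $m|m'|$, so $\mathcal E\ge m_0^2/2$. In this case $\iint G(v)\le C(b+\mathcal E)\le C'b\,\mathcal E$. Integrating in the frozen variables gives $I_g(v)\ge(c/b)\int G(v)$, which is the lower bound.
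\end{proof}

\step{Step 2: choice of the cross-sections.} Starting from $\xi_1=1$, let $g_j$ and $c_j\le\xi_j^2$ be given by Lemma \ref{cost} with $\xi_0=\xi_j$, and choose $\xi_{j+1}>0$ with $12\xi_j\xi_{j+1}<c_j$. Put $\xi_i'=3\xi_{i+1}$ for $1\le i<k$, so that $\xi_{i+1}<\xi_i'<\xi_i$.

For $\eps>0$ and $0<\xi<1/\eps$, let $\omega_\xi=\omega(1-\eps\xi,\xi/\eps)$. By scaling, for fixed $\xi$ and $\eps\to0$,
$$2\xi+\frac{c_j}\xi-o(1)\le\frac{\Lambda_{g_j}(\omega_\xi)-1}\eps\le2\xi+\frac{\xi_j^2}\xi+o(1).$$
At $\xi=\xi_j$ the upper bound tends to $3\xi_j$. At each $\xi=\xi_i'$ the limit of the lower bound exceeds $4\xi_j$. Indeed, $2\xi_i'\ge6\xi_j$ if $i<j$, and $c_j/\xi_i'>4\xi_j$ if $i\ge j$. We fix a small $\eps$ and multiply $g_j$ by $1+4\eps\xi_j$. Then
\begin{equation}\label{pattern}
\Lambda_{g_j}(\omega_{\xi_j})<1<\Lambda_{g_j}(\omega_{\xi_i'})\quad\text{for all }i,j.
\end{equation}

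\step{Step 3: superposition.} Let $\tilde g_1=g_1$ and $\tilde g_j(s)=\tilde g_{j-1}(s)+M_j\,g_j(s/M_j)$. We choose the constants $M_j$ inductively so that $0$ is the only minimizer for each $(\omega_{\xi_i'},\tilde g_j)$.

This is possible for the following reason. If $v$ is such a minimizer, then $v/M_j$ is a minimizer for a nonlinearity which tends uniformly to $g_j$ as $M_j\to\infty$. By Lemma \ref{comp} and \eqref{pattern}, $v/M_j\to0$ uniformly. So for large $M_j$ the new term vanishes on the range of $v$. Then $I_{\tilde g_{j-1}}(v)=I_{\tilde g_j}(v)\le0$, and $v=0$ by the induction hypothesis.

The function $g=\tilde g_k$ is smooth, bounded and nondecreasing, and it vanishes on some interval $[0,s_0]$ with $s_0>0$. Let $e_\xi$ be the minimum of $I_g$ on $H^1_0(\omega_\xi)$. All the terms of $g$ are nonnegative, so \eqref{pattern} gives $e_{\xi_j}<0$ for every $j$.

\step{Step 4: a long convex domain.} Consider the convex polytope
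$$K_\ell=\{(x_1,x');\ 0<x_1<\ell/\eps,\ x'\in\omega_{x_1/\ell}\},$$
which is a tetrahedron when $N=3$. We claim that, for large $\ell$, every minimizer $u$ for $(K_\ell,g)$ has the following property:
\begin{equation}\label{star}
\begin{array}{l}
u<s_0/2\text{ on the $k-1$ hyperplanes }\{x_1=\ell\xi_i'\},\text{ and}\\
u>s_0\text{ somewhere in each of the $k$ regions which they delimit.}
\end{array}
\end{equation}

Take any minimizers $u_\ell$ with $\ell\to\infty$. By Lemma \ref{comp}, a subsequence of $u_\ell(\cdot+\ell\xi e_1)$ converges to a minimizer $v$ in the cylinder $\R\times\omega_\xi$. Compare $v$ on $\{|x_1|<T\}$ with a minimizer of the cross-section, interpolating linearly on the two unit intervals at the ends. Letting $T\to\infty$, we get
\begin{equation}\label{excess}
\int_\R\Big(\frac12\|\partial_1v(x_1,\cdot)\|_{L^2}^2+I_g(v(x_1,\cdot))-e_\xi\Big)dx_1<\infty.
\end{equation}

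If $\xi=\xi_j$, then $\sup v>s_0$. Otherwise $I_g(v(x_1,\cdot))\ge0>e_\xi$ for all $x_1$, contradicting \eqref{excess}.

If $\xi=\xi_i'$, then $e_\xi=0$. By \eqref{excess} there are $T_n^\pm\to\pm\infty$ along which $v(T_n^\pm,\cdot)$ is a minimizing sequence. It tends in $H^1_0(\omega_\xi)$ to the only minimizer $0$. Between $T_n^-$ and $T_n^+$, compare $v$ with the function which interpolates linearly to $0$ on the two end unit intervals and vanishes elsewhere. This shows that the integral \eqref{excess} is zero. So almost every slice of $v$ is a minimizer, and $v\equiv0$. The claim follows.

\step{Step 5: conclusion.} Fix such an $\ell$. By Lemma \ref{comp}, \eqref{star} still holds for all minimizers when $K_\ell$ is replaced by a nearby smooth uniformly convex domain $K$, and $g$ by $g+\eta$ with $\eta>0$ small. Choose $\eta$ by Lemma \ref{select}, and let $u$ be the minimizer. The set $\{u>s_0\}$ has at least $k$ components. The function $u/\eta$ proves the first assertion, with $\Omega=K$ and $f(s)=1+g(\eta s)/\eta$.

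For the second assertion take $\Omega=K+B_r(0)$, so that $\Omega_r=K$. Apply Lemma \ref{transfer} to $g+\eta$. For large $\kappa$, every minimizer $u$ for $(\Omega,f_\kappa)$ is such that $(u-e^{\kappa r})_+$ satisfies \eqref{star}. Since $f_\kappa\ge\eta$, we can smooth $f_\kappa$, apply Lemma \ref{select} and rescale as before. Finally, $\Omega/r$ has support function $1+h_K/r$, where $h_K$ is that of $K$. It tends to the unit ball in $C^\infty$ as $r\to\infty$.\qed

\end{document}
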